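\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\e{{\epsilon}}
\newcommand\cB{{\mathcal B}}
\newcommand\cT{{\mathcal T}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cH{{\mathcal H}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{cor}[remark]{Corollary}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{definition}[remark]{Definition}

\begin{document}
\title[Sharp a-priori bounds for cubic Schr\"odinger systems]{The sharp range of a-priori bounds for 1-d cubic Schr\"odinger systems in negative Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hamiltonian, phase invariant cubic Schr\"odinger systems on the line, with no assumption on integrability or on the sign of the nonlinearity. We obtain a-priori $H^s$ bounds and global weak solutions for $s_*<s<0$, where $s_*=\frac{1-\sqrt{17}}8$. Although $s_*$ lies above the scaling exponent $-\frac12$, it cannot be lowered: two coupled focusing NLS equations, with any positive non-integrable coupling, exhibit norm inflation for $-\frac12<s<s_*$.
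\end{abstract}
\maketitle

\section{Introduction}

We consider the cubic Schr\"odinger system
\begin{equation}\label{nls}
Lu:=iu_t+u_{xx}=F(u),\qquad u(0)=u_0,\qquad u:\R\times\R\to\mathbb C^n .
\end{equation}
Here $F=\partial H/\partial\bar z$, where $H$ is a real homogeneous quartic polynomial with $H(e^{i\theta}z)=H(z)$. For $n=1$ this is the cubic NLS. The basic example with $n=2$ is the coupled system of nonlinear optics,
\begin{equation}\label{cnls}
Lu_1=-2(|u_1|^2+\beta|u_2|^2)u_1,\qquad Lu_2=-2(\beta|u_1|^2+|u_2|^2)u_2,
\end{equation}
which is integrable only for $\beta=0$ and $\beta=1$, see \cite{ZS}.

Mass, momentum and energy are conserved by \eqref{nls}. By the argument of Tsutsumi \cite{Ts}, the problem is globally well-posed in $L^2$, higher regularity persists, and the $L^4_tL^\infty_x$ norm on unit time intervals is bounded in terms of the mass. The system has the scaling and Galilean symmetries
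\[
u\to\lambda u(\lambda^2t,\lambda x),\qquad u\to e^{icx-ic^2t}u(t,x-2ct),
\]
so the critical space is $\dot H^{-\frac12}$.

The first a-priori bounds below $L^2$ for the cubic NLS are due to Christ-Colliander-Tao \cite{CCT}, for $s>-\frac1{12}$, and to Koch-Tataru \cite{KT1}, for $s\geq-\frac16$. The latter range was extended to $s\ge-\frac14$ in \cite{KT2}. None of these arguments uses integrability, and it is noted in \cite{CCT} that the method there applies to systems. The full range $s>-\frac12$ was reached with integrable tools, first for a-priori bounds by Koch-Tataru \cite{KT3} and Killip-Visan-Zhang \cite{KVZ}, and then for well-posedness by Harrop-Griffiths, Killip and Visan \cite{HKV}. Recently Ifrim-Martinez-Tataru \cite{IMT} proved a-priori bounds for all $s>-\frac12$ for a class of non-integrable scalar equations. Their proof depends on a defocusing assumption.

One of the questions behind \cite{KT1} is whether low regularity results of this kind can be had without the integrable structure. When solitons are present, $-\frac14$ is the lowest exponent we know to have been reached in this way. In this article we determine how far one can go. The answer is
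\[
s_*=\frac{1-\sqrt{17}}8=-0.3903\ldots
\]

\begin{theorem}\label{main}
Let $s_*<s<0$, $M>0$ and $\delta_0>0$. There is a constant $C$ such that every solution to \eqref{nls} with $u_0\in L^2$ and $\|u_0\|_{H^s}\le M$ satisfies
\begin{equation}\label{apriori}
\|u(t)\|_{H^s}\le C(1+|t|)^{\delta_0}\|u_0\|_{H^s},\qquad t\in\R .
\end{equation}
\end{theorem}

To give a meaning to the nonlinearity for $H^s$ functions we need some notation. Write $F(u)=F(u,u,u)$, where $F(z_1,z_2,z_3)$ is linear and symmetric in $z_1,z_3$ and antilinear in $z_2$. Fix a smooth even function $0\le\chi\le1$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$, and let $P_{\le\lambda}=\chi(D/\lambda)$. Frequency scales are always powers of $2$. We denote by $F_r$ the trilinear operator obtained by inserting in $F$ the symbol
\[
\chi\Big(\frac{\xi_1-\xi_2}{Br}\Big)\chi\Big(\frac{\xi_3-\xi_2}{Br}\Big),
\]
where $B$ is a large universal power of $2$. Thus $F_r$ retains the interactions of range $\lesssim r$ in frequency. We set $G_r=F_r-F_{r/2}$.

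\begin{theorem}\label{weak}
Let $s_*<s<0$ and $u_0\in H^s$. There exists $u\in C(\R;H^s)$ with $u(0)=u_0$ which satisfies \eqref{apriori} and solves \eqref{nls} in the following sense: for each $\lambda$, $P_{\le\lambda}F_\mu(u)\to P_{\le\lambda}Lu$ in distributions as $\mu\to\infty$.
\end{theorem}

\begin{theorem}\label{inflation}
Let $\beta>0$, $\beta\ne1$ and $-\frac12<s<s_*$. For each $\e>0$ there are a solution $u$ to \eqref{cnls} with Schwartz initial data and a time $0<t<\e$ such that
\[
\|u(0)\|_{H^s}<\e,\qquad \|u(t)\|_{H^s}>\e^{-1}.
\]
\end{theorem}

\begin{remark}
In particular, the bounds of \cite{KT3,KVZ} for $s<s_*$ are destroyed by an arbitrarily weak coupling of two focusing equations. We leave open the endpoint $s=s_*$, and we make no claim of uniqueness in Theorem~\ref{weak}.
\end{remark}

As in \cite{IT,IMT}, we propagate long time bilinear estimates by means of frequency localized density-flux identities, and we remove the $high\times high\times medium\to low$ interactions, as in \cite{IMT}, by a normal form. However, the global $L^6$ bound on which those papers rest is false for solitons. Instead we show that most frequencies stay free of solitons for very long times, and act as barriers to the transport of mass.

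We work with the norm
\[
\|u_0\|_{\cB}=\sup_{\lambda\ge1}\lambda^{-\sigma}\|P_{\le\lambda}u_0\|_{L^2},\qquad \tfrac38\le\sigma<-s_*,
\]
and with space-time norms $X$, $Y_\lambda$ and $M_\lambda$ which are introduced in the next section. The $X(J)$ norm dominates $L^\infty\cB$, and its square is subadditive in the time interval $J$. The $M_\lambda$ norm dominates $L^\infty L^2$. The proof of Theorem~\ref{main} has three parts. The first one is linear.

\begin{proposition}\label{plin}
We have $\|u\|_{X(J)}\lesssim\|u\|_{L^\infty\cB}+\|Lu\|_{L^1L^2}$.
\end{proposition}

The second one bounds the low frequency output of the high frequencies. This is the only place where $s_*$ enters.

\begin{proposition}\label{pnonlin}
There are $\delta>0$ and $C_2\gg1$ with the following property. Let $u$ be an $H^\infty$ solution with $\|u\|_{X([0,T])}\le\e\ll1$. For $\lambda\ge1$ and $\mu>C_2\lambda$ we can write $P_{\le\lambda}G_\mu(u)=Lh+f$, where $h\in C^1L^2$ and $f$ have frequency support in $[-2\lambda,2\lambda]$ and
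\[
\|h\|_{M_\lambda}+\lambda^2\|h\|_{Y_\lambda}+\|f\|_{Y_\lambda}\lesssim\e^3\lambda^{1-2\sigma}\mu^{-\delta}\log(\mu/\lambda).
\]
Moreover $h=0$ for all but finitely many pairs $(\lambda,\mu)$.
\end{proposition}

The third one propagates the norms.

\begin{proposition}\label{penergy}
For each $K$ there is $\kappa>0$ such that every $H^\infty$ solution with $\|u\|_{X([0,T])}\le\e\ll1$ and $T\le\e^{-K}$ satisfies
\[
\|u\|_{X([0,T])}\lesssim\|u_0\|_{\cB}+\e^{1+\kappa}.
\]
\end{proposition}

In Section~\ref{sspaces} we explain the value of $s_*$ and define the spaces. Section~\ref{sbilin} contains Proposition~\ref{plin} and the bilinear estimate. Propositions~\ref{pnonlin} and \ref{penergy} are proved in Sections~\ref{snonlin} and \ref{senergy}, and Theorem~\ref{inflation} in Section~\ref{sinflation}. We end the introduction by deducing Theorems~\ref{main} and \ref{weak}.

The map $u\to\bar u(-t)$ preserves our class of systems, so we may take $t\geq0$. By $L^2$ well-posedness we may take $u_0\in H^\infty$. We claim that for each $K$
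\begin{equation}\label{small}
\|u_0\|_\cB\ll1,\quad T\le\|u_0\|_\cB^{-K}\quad\Longrightarrow\quad\|u\|_{X([0,T])}\lesssim\|u_0\|_\cB .
\end{equation}
Let $\e=C_0\|u_0\|_\cB$, and cut $[0,T]$ into intervals on which $\|F(u)\|_{L^1L^2}\le\|u_0\|_\cB$. Suppose that the $X$ norm up to one of the division points is at most $\e$. By Proposition~\ref{penergy}, with $K+1$ in place of $K$, it is then $\lesssim\|u_0\|_\cB$, with a constant independent of $C_0$. Duhamel's formula and Proposition~\ref{plin} give the same bound up to the next division point, with a larger constant. For large $C_0$ this is at most $\e$, and \eqref{small} follows by induction.

We pass to $H^s$ by rescaling and summing, as in \cite{KT2}. Choose $\sigma>-s$ and set
\[
\beta_\nu=\sup_{\lambda\ge1}\lambda^{-\sigma}\|P_{\le\lambda\nu}u_0\|_{L^2},\qquad\text{so that}\qquad\sum_{\nu\ge1}\nu^{2s}\beta_\nu^2\lesssim\|u_0\|_{H^s}^2 .
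\]
The data of the solution $\nu^{-1}u(\nu^{-2}t,\nu^{-1}x)$ has $\cB$ norm $\nu^{-\frac12}\beta_\nu\lesssim\nu^{-\frac12-s}M$. If $K$ is large then \eqref{small} applies to it up to the time $\nu^2T$, for all $\nu\ge\nu_0\approx_M(1+T)^{\delta_0}$. Hence
\begin{equation}\label{envelope}
\sup_{0\le t\le T}\|P_{\le\nu}u(t)\|_{L^2}\lesssim\beta_\nu,\qquad\nu\ge\nu_0 .
\end{equation}
Since $\|u\|_{H^s}^2\approx\sum_{\nu\ge1}\nu^{2s}\|P_{\le\nu}u\|_{L^2}^2$ and $\beta_{\nu_0}\lesssim\nu_0^{-s}\|u_0\|_{H^s}$, we obtain \eqref{apriori}.

For Theorem~\ref{weak}, let $u^j$ be the solution with data $P_{\le2^j}u_0$. Fix $T$. After a rescaling independent of $j$, Proposition~\ref{pnonlin} gives
\[
P_{\le\lambda}(Lu^j-F_\mu(u^j))=Lh+f,\qquad\|h\|_{L^\infty L^2}+\|f\|_{Y_\lambda}\lesssim_\lambda\mu^{-\delta/2}
\]
for large $\mu$. We will see that $Y_\lambda$ functions can be tested against $C_0^\infty$ functions, and against time independent $L^2$ functions of frequency $\lesssim\lambda$. The latter shows that the $P_{\le\lambda}u^j$ are equicontinuous in $L^2$. By \eqref{envelope} the $H^s$ frequency tails are uniformly small. So a subsequence converges, weakly in $H^s$ at each time, to some $u\in C([0,T];H^s)$, and each $P_{\le\lambda}u^j$ converges boundedly and locally uniformly. We can therefore pass to the limit in $P_{\le\lambda}F_\mu(u^j)$ and then let $\mu\to\infty$. A diagonal argument in $T$ completes the proof.

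\section{The function spaces}\label{sspaces}

We start with a heuristic computation, which is made rigorous in Section~\ref{sinflation}. An $H^{-\sigma}$ solution may carry mass $m=\mu^{2\sigma}$ at frequency $\mu$. This allows for a soliton which has speed $2\mu$, and whose components oscillate against each other with a time frequency of size $m^2$. As it crosses a slow wave, it imprints on it a pattern of relative amplitude $m/\mu$ and wave number $\alpha\approx m^2/\mu$. Suppose that the slow wave has frequency $\alpha$, and the allowed mass $\alpha^{2\sigma}$. Then a part of it is scattered to frequency $O(1)$, as in the Raman effect. This part has mass
\[
(m/\mu)^2\alpha^{2\sigma}=\mu^{2(4\sigma^2+\sigma-1)},
\]
which is bounded exactly when $\sigma\le-s_*$.

Our norms must hold up for long times in the presence of solitons, so they should not compare the solution with the linear flow. They only record that a wave crosses each transversal curve at most once.

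A \emph{window} is a frequency interval $I=I(c,r)=[c-r,c+r]$ with $r$ a power of $2$. We write $I_0=I(0,1)$, $P_I=\chi((D-c)/r)$ and $P_{10I}=\chi((D-c)/10r)$. Let $\Theta\ge1000$ be a universal constant, fixed in Lemma~\ref{llin}, and let $B\ge100\Theta$. A Lipschitz curve $x=\gamma(t)$ is \emph{admissible} for $I$ if either $\gamma'-2c\ge\Theta r$ a.e.\ or $\gamma'-2c\le-\Theta r$ a.e.

\begin{definition}
For a compact time interval $J$ and a continuous function $v$ on $J\times\R$ we set
\[
\|v\|_{Z_I(J)}^2=\|v\|_{L^\infty L^2}^2+r^{-1}\|v\|_{L^\infty}^2+\sup_{\gamma\ \mathrm{admissible}}\int_J|\gamma'-2c|\,|v(t,\gamma(t))|^2dt .
\]
The dual norm is $\|f\|_{Y_I(J)}=\sup\{\int_J\int|f||\phi|\,dxdt:\|\phi\|_{Z_I(J)}\le1\}$. For $I=I(0,\lambda)$ we write $Z_\lambda$ and $Y_\lambda$.
\end{definition}

These norms are monotone in the modulus of the function, invariant under translations and covariant under Galilean transformations. A multilinear operator with a smooth symbol is a superposition of products of translates of its arguments, with total weight the $L^1$ norm of its kernel. So in our estimates such operators can be treated as products, and we do this without comment. Under the scaling $v\to r^{-1}v(r^{-2}t,r^{-1}x)$, $f\to r^{-3}f(r^{-2}t,r^{-1}x)$, which maps $I(0,r)$ to $I_0$, both norms are multiplied by $r^{-\frac12}$.

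Let $I'=I(c',r')$ with $r'\le r/2$ and $|c-c'|\le100r$. A curve which is admissible for $I$ is admissible for $I'$, with a comparable weight. Hence
\begin{equation}\label{mono}
\|v\|_{Z_I}\lesssim\|v\|_{Z_{I'}},\qquad\|f\|_{Y_{I'}}\lesssim\|f\|_{Y_I}.
\end{equation}

The square of the $Z_I(J)$ norm is subadditive in $J$. Gluing test functions, we see that the square of the $Y_I(J)$ norm is superadditive. Also $\|f\|_{Y_I}\le\|f\|_{L^1L^2}$, so for $f\in L^1L^2$ the $Y_I(J)$ norm is continuous in the endpoints of $J$. Thus, for $k\geq1$, we can cut $J$ into $O(k)$ intervals $J_i$ with
\begin{equation}\label{divide}
\|f\|_{Y_I(J_i)}\le k^{-\frac12}\|f\|_{Y_I(J)} .
\end{equation}

For $h$ with frequency support in $[-2\lambda,2\lambda]$ we set
\[
\|h\|_{M_\lambda}=\sup_{|c|\le4\lambda}\|h(t,x+2ct)\|_{L^2_xL^\infty_t}.
\]
Along an admissible curve $\gamma(t)-2ct$ is monotone. Using also Bernstein's inequality and \eqref{mono}, we get
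\begin{equation}\label{MZ}
\|h\|_{Z_\lambda}+\sup_I\|P_Ih\|_{Z_I}\lesssim\|h\|_{M_\lambda}.
\end{equation}

Finally we define $X$. Since $\sigma<\frac25$ and $4\sigma^2+\sigma<1$, we can fix $\theta\in(2\sigma,1)$ and $\delta>0$ so that $b=1-2\sigma-\delta$ satisfies
\begin{equation}\label{exponents}
3\sigma-1\le b,\qquad\sigma(2\sigma+\theta-1)\le b .
\end{equation}
As $\sigma\ge\frac38$, we also have $b\le2\sigma-\frac12\le\sigma$. Let $\mathcal I$ be the family of windows with $r\ge1$ and $|c|\le C_1r^{1/\theta}$. The constant $C_1\ge100B$ depends on the exponent $K$ in Proposition~\ref{penergy}, and is chosen at the end of Section~\ref{senergy}. Then
\[
\|u\|_{X(J)}=\sup_{I(c,r)\in\mathcal I}(|c|+r)^{-\sigma}\|P_Iu\|_{Z_I(J)} .
\]
So at frequency $\mu$ we use all windows which are somewhat wider than the widest possible soliton.

\section{Linear and bilinear estimates}\label{sbilin}

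By a \emph{weight} we mean a function $A=\psi(x-\gamma(t))$, where $\gamma$ is admissible for $I_0$, $\psi\in C^1$, $\|\psi\|_{L^\infty}\le1$ and $\|\psi'\|_{L^1}\le1$. This includes $A=1$. For two functions $w_1,w_2$ the local mass identity reads
\begin{equation}\label{mass}
\begin{split}
\Big[\int A\,\mathbf m\,dx\Big]_{t_1}^{t_2}&+\int_{t_1}^{t_2}\!\!\int\psi'(x-\gamma)(\gamma'\mathbf m-\mathbf j)\,dxdt\\
&=\int_{t_1}^{t_2}\!\!\int A\im(Lw_1\cdot\bar w_2+Lw_2\cdot\bar w_1)\,dxdt,
\end{split}
\end{equation}
where $\mathbf m=\re(w_1\cdot\bar w_2)$ and $\mathbf j=\im(\partial_xw_1\cdot\bar w_2+\partial_xw_2\cdot\bar w_1)$.

\begin{lemma}\label{llin}
Let $\Theta$ be large. If $w\in C^1(J;L^2)$ has frequency support in $[-2,2]$ then
\[
\|w\|_{Z_1}^2\lesssim\|w\|_{L^\infty L^2}^2+\sup_A\Big|\int_J\!\int A\im(Lw\cdot\bar w)\,dxdt\Big| .
\]
In particular $\|w\|_{Z_1}\lesssim\|w\|_{L^\infty L^2}+\|Lw\|_{Y_1}$.
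\end{lemma}

\begin{proof}
Take $w_1=w_2=w$ and $\psi=\pi^{-1}\arctan$ in \eqref{mass}. Both $w$ and $w_x$ are convolutions of $w$ with Schwartz functions. Hence
\[
|w(t,\gamma)|^2+\int\psi'(x-\gamma)|\mathbf j|\,dx\lesssim\int\psi'(x-\gamma)|w|^2dx .
\]
For $|\gamma'|\ge\Theta$ the term $\gamma'\mathbf m$ dominates, and the first bound follows. It shows that $\|w\|_{Z_1}$ is finite, and then implies the second one.
\end{proof}

Proposition~\ref{plin} follows by applying this to each $P_Iu$, after a Galilean transformation and a rescaling.

Long time bilinear bounds are usually derived from interaction Morawetz identities \cite{PV,IT}. Here they follow from the $Z$ bounds alone, with no equation. The proof is a weighted form of Mirsky's argument \cite{Mi}. Chains and antichains were related to Lipschitz curves in the plane by Alberti-Cs\"ornyei-Preiss \cite{ACP}.

\begin{proposition}\label{bilinear}
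Let $I_j=I(c_j,r_j)$ with $d=c_2-c_1\ge\Theta\max\{r_1,r_2\}$. Then
\[
\big\||v_1||v_2|\big\|_{L^2(J\times\R)}\lesssim d^{-\frac12}\|v_1\|_{Z_{I_1}(J)}\|v_2\|_{Z_{I_2}(J)} .
\]
\end{proposition}

\begin{proof}
Normalize both norms to $1$, and use the coordinates $\tau=td$, $y=x-(c_1+c_2)t$. With respect to $d\tau+|dy|$, the integral of $|v_1|^2$ over any nondecreasing Lipschitz graph $y(\tau)$ is at most $1$. The same holds for $|v_2|^2$ and nonincreasing graphs. By continuity, vertical segments may be allowed.

Take finitely many squares $Q$ of a grid of mesh $h$, contained in the time strip, and let $a_Q=\inf_Q|v_1|^2$, $b_Q=\inf_Q|v_2|^2$. Order the squares by comparing both coordinates. The centers of a chain lie on a nondecreasing polygonal line, which we extend horizontally at both ends. It has length at least $h$ in each of these squares, so $\sum a_Q\le h^{-1}$ over each chain. In the same way $\sum b_Q\le h^{-1}$ over each antichain.

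Let $S_Q\le h^{-1}$ be the largest sum of $a_{Q'}$ over a chain which ends at $Q$. The intervals $(S_Q-a_Q,S_Q]$ of two comparable squares are disjoint. So the squares whose intervals contain a given $\ell\in(0,h^{-1}]$ form an antichain. Integrating in $\ell$ gives $h^2\sum a_Qb_Q\le1$. In the limit $\int|v_1|^2|v_2|^2d\tau dy\le1$, as claimed.
\end{proof}

\begin{cor}\label{ctrans}
Let $I$ be a window with center $c$ and radius at most $r$. Then
\[
r\|P_{10I}G_r(v)\|_{Y_I}+\|P_{10I}G_r(v)\|_{L^2}\lesssim\sup_{|c'-c|\le5Br}\|P_{I(c',r)}v\|_{Z_{I(c',r)}}^3 .
\]
\end{cor}

\begin{proof}
Split each input into $O(1)$ windows of radius $r$. By symmetry we may assume that $|\xi_1-\xi_2|\ge Br/2$. Then $\xi_3$ is at the same distance from the output frequency. For the $Y_I$ bound we apply Proposition~\ref{bilinear} to the first two inputs, and to the third input and the test function. For the $L^2$ bound we put the third input in $L^\infty$.
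\end{proof}

\section{The cubic nonlinearity}\label{snonlin}

This section is devoted to Proposition~\ref{pnonlin}. Since $u$ is smooth, $\|G_\mu(u)\|_{L^1L^2}\le\e^3\mu^{-1}$ for all $\mu$ above some threshold, and there we take $h=0$. So we can argue by downward induction on $\lambda$. Summing the conclusion at a level $\nu$ over $\mu>C_2\nu$ gives $h_\nu,f_\nu$ such that $v_\nu=P_{\le\nu}u-h_\nu$ solves
\begin{equation}\label{vnu}
Lv_\nu=P_{\le\nu}F_{C_2\nu}(u)+f_\nu,
\end{equation}
with
\begin{equation}\label{hnu}
\|h_\nu\|_{M_\nu}+\nu^2\|h_\nu\|_{Y_\nu}+\|f_\nu\|_{Y_\nu}\lesssim\e^3\nu^b .
\end{equation}
For $\nu>\lambda$ we only use that the left side is at most $\e\nu^b$, so the constants do not grow in the induction. Each bound below carries a factor $\e^3$, which we omit.

Let $\xi=\xi_1-\xi_2+\xi_3$ be the output frequency, so $|\xi|\le2\lambda$, and set
\[
p=\xi_2-\xi_3=\xi_1-\xi,\qquad q=\xi_2-\xi_1=\xi_3-\xi .
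\]
Using the symmetry in $\xi_1,\xi_3$, we can replace the symbol of $G_\mu$ by
\[
\big[\chi(p/B\mu)-\chi(2p/B\mu)\big]\big[\chi(q/B\mu)+\chi(2q/B\mu)\big].
\]
Here $B\mu/2\le|p|\le2B\mu$. We decompose the second factor into a piece with $|q|\le2\lambda$, labeled $\alpha=\lambda$, and pieces with $\alpha/2\le|q|\le2\alpha$, $\lambda<\alpha\le2B\mu$. Let $\cT$ be one of the resulting trilinear operators, including the projection $P_{\le\lambda}$. It suffices to decompose $\cT(u,u,u)$ as in the proposition, with the bound
\[
S_*=\lambda^{1-2\sigma}\mu^{-\delta}.
\]

We first collect estimates for $\cT=\cT(w_1,w_2,w_3)$. Let $\nu=8B\mu$, and let $\|w\|_*$ be the supremum of $\|P_Iw\|_{Z_I}$ over the windows of radius $\mu$ with $|c|\le5B\mu$. Split the inputs into such windows, and let $\phi\in Z_\lambda$ be a test function. Proposition~\ref{bilinear} applies to $w_1\phi$ and to $w_2w_3$, and also to $w_1w_3$ if $\alpha\le\mu$. Using both of the first two pairs, or else the second one and Bernstein's inequality, we obtain
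\begin{equation}\label{T1}
\|\cT\|_{Y_\lambda}+(\lambda\mu)^{-\frac12}\|\cT\|_{L^2}\lesssim\mu^{-1}\|w_1\|_*\|w_2\|_*\|w_3\|_* .
\end{equation}
Using one pair, and putting the remaining factor in $L^\infty$, we obtain
\begin{equation}\label{T2}
\|\cT\|_{Y_\lambda}\lesssim\|w_i\|_{L^2}\prod_{j\ne i}\|w_j\|_* .
\end{equation}
If $\alpha\le\mu$ and $i\in\{1,2\}$ then the remaining factor can be taken to be $\phi$, and \eqref{T2} improves by $(\lambda/\mu)^{\frac12}$. Putting both $w_3$ and $\phi$ in $L^\infty$ gives
\begin{equation}\label{T3}
\|\cT\|_{Y_\lambda}\lesssim\lambda^{\frac12}\|w_3\|_{L^\infty}\|w_i\|_{Y_\nu}\|w_j\|_{Z_\nu},\qquad\{i,j\}=\{1,2\}.
\end{equation}
Finally, apart from $P_{\le\lambda}$, the operator $\cT$ has the form
\[
\iint k_1(y)k_2(z)F(w_1(x+z),w_2(x+y+z),w_3(x+y))\,dydz
\]
with $\|k_1\|_{L^1}\lesssim1$ and $|k_2|\lesssim\alpha$. Cauchy-Schwarz in $z$ yields
\begin{equation}\label{T4}
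|\cT|\lesssim\alpha\|w_1\|_{L^\infty L^2}\|w_2\|_{L^\infty L^2}\ k*|w_3|,\qquad\|k\|_{L^1}\lesssim1 .
\end{equation}
The same bound holds for $F_r$, with $r$ in place of $\alpha$.

We can replace the inputs by $P_{\le\nu}u$, $P_{\le\nu}u$ and $P_{\le4\alpha}u$. Their $*$ norms are $\lesssim\mu^\sigma,\mu^\sigma,\alpha^\sigma$, where for $\alpha\ll\mu$ we use \eqref{mono}. Then \eqref{T1} gives the bound
\[
S=\mu^{2\sigma-1}\alpha^\sigma .
\]
This equals $S_*$ when $\alpha=\alpha_*$, where $\alpha_*^\sigma=\lambda^{1-2\sigma}\mu^b$. By \eqref{exponents},
\begin{equation}\label{astar}
\alpha_*\ge\lambda,\qquad\alpha_*\ge\lambda^{\frac12}\mu^{2\sigma+\theta-1},\qquad\mu^{5\sigma-2}\le\mu^{2\sigma-1+b}\le S_* .
\end{equation}
If $\alpha\le\alpha_*$ we take $h=0$ and are done. From here on $\alpha>\alpha_*$, and we need to gain the factor $g=S_*/S=(\alpha_*/\alpha)^\sigma$.

By \eqref{MZ} and \eqref{T1}, the terms which contain $h_\nu$ or $h_{4\alpha}$ are $O(\mu^{2\sigma-1+b})$ in $Y_\lambda$. This leaves us with $\cT_0=\cT(v_\nu,v_\nu,v_{4\alpha})$. We have
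\[
\xi_1^2-\xi_2^2+\xi_3^2-\xi^2=-2pq .
\]
Let $\cT'$ be obtained by dividing the symbol of $\cT$ by $-2pq$. It satisfies \eqref{T1}--\eqref{T4} with an extra factor $(\alpha\mu)^{-1}$. For $h_0=\cT'(v_\nu,v_\nu,v_{4\alpha})$ we have $Lh_0=\cT_0+\mathcal R$, where
\[
\mathcal R=\cT'(Lv_\nu,v_\nu,v_{4\alpha})-\cT'(v_\nu,Lv_\nu,v_{4\alpha})+\cT'(v_\nu,v_\nu,Lv_{4\alpha}).
\]

\begin{lemma}
We have $\|\mathcal R\|_{Y_\lambda}\lesssim S_*$.
\end{lemma}

\begin{proof}
We substitute \eqref{vnu}. The terms with $f_\nu$ are $O(\mu^{2\sigma-1+b})$ by \eqref{T3}. So is the term with $f_{4\alpha}$, by \eqref{T4} and \eqref{mono}.

To treat the cubic terms, let $\nu'\approx\mu$ be either $\nu$ or $4\alpha$. For $\mu^\theta\le r\le\mu/16B$ with $r\le C_2\nu'$ we split $P_{\le\nu'}F_{C_2\nu'}(u)$ into
\[
N_1=P_{\le\nu'}F_r(u),\qquad N_2=\sum_{r<r'\le C_2\nu'}P_{\le\nu'}G_{r'}(u).
\]
This range of $r$ is not empty if $C_2$ is large. We claim that
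\begin{equation}\label{N12}
\|N_1\|_*\lesssim r\mu^{3\sigma},\qquad\|N_2\|_{L^2}\lesssim(\mu/r)^{\frac12}\mu^{3\sigma}.
\end{equation}
If $I$ has radius $\mu$ then $P_IF_r(u)=P_IF_r(P_{10I}u)$, and $\|P_{10I}u\|_{Z_I}\lesssim\mu^\sigma$ by \eqref{mono}. So the first bound follows from \eqref{T4} for $F_r$. The second one follows from Corollary~\ref{ctrans} and the almost orthogonality of the $O(\mu/r')$ output windows. All the windows involved are in $\mathcal I$.

{\bf Case 1.} $64BC_2\alpha>\mu$. Here $\alpha\approx\mu$, and we use \eqref{N12} with $r=\mu/16B$ for all three inputs. By \eqref{T1} for $N_1$ and \eqref{T2} for $N_2$, each term is $O(\mu^{5\sigma-2})$.

{\bf Case 2.} $64BC_2\alpha\le\mu$. The cubic term in $Lv_{4\alpha}$ only involves $P_{\le\alpha'}u$, where $\alpha'=32BC_2\alpha\le\mu/2$. We put two factors in $L^\infty$ and one in $Z_{\alpha'}$. By \eqref{mono} its $*$ norm is $O(\alpha^{3\sigma+1})$, so by \eqref{T1} it contributes $O(\mu^{5\sigma-2})$.

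For the first two inputs we use \eqref{N12} with $r\approx\mu^\theta$. By \eqref{T1}, and by the improved form of \eqref{T2}, the contributions of $N_1$ and $N_2$ are bounded by
\[
S\,\frac{\mu^{2\sigma+\theta-1}}{\alpha},\qquad\text{respectively}\qquad S\,\frac{\lambda^{\frac12}\mu^{2\sigma-\theta/2}}{\alpha}.
\]
Now $2\sigma-\theta/2\le\sigma\le2\sigma+\theta-1$. By \eqref{astar} both are at most $S\alpha_*/\alpha\le gS=S_*$.
\end{proof}

We have no $M_\lambda$ bound for $h_0$, so we modify it by damping. Let $\Omega=g\alpha\mu\ge\alpha_*\mu\ge\lambda^2$, and define $h$ by
\[
(L+i\Omega)h=\cT_0,\qquad h(0)=h_0(0).
\]
Then $\cT_0=Lh+f$ with $f=i\Omega h$, and $(L+i\Omega)(h-h_0)=-\mathcal R-i\Omega h_0$. At frequencies $\lesssim\lambda$, the forward fundamental solution of $L+i\Omega$ has $L^1_{t,x}$ norm $O(\Omega^{-1})$. Therefore
\[
\lambda^2\|h\|_{Y_\lambda}\le\|f\|_{Y_\lambda}\lesssim\Omega\|h_0\|_{Y_\lambda}+\|\mathcal R\|_{Y_\lambda}\lesssim gS+S_*\lesssim S_* .
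\]

It remains to bound $h$ in $M_\lambda$. For $|c|\le4\lambda$ the equation gives
\[
\Omega\|h\|_{L^2}+\|(\partial_t+2c\partial_x)h\|_{L^2}\lesssim\Omega^{\frac12}\|h_0(0)\|_{L^2}+\|\cT_0\|_{L^2}.
\]
Bernstein's inequality shows that $\|h_0(0)\|_{L^2}\lesssim(\lambda/\alpha)^{\frac12}S$, and $\|\cT_0\|_{L^2}\lesssim(\lambda\mu)^{\frac12}S$ by \eqref{T1}. Integrating the derivative of $|h|^2$ along the lines of speed $2c$, we get
\[
\|h\|_{M_\lambda}^2\lesssim\|h_0(0)\|_{L^2}^2+\Omega^{-1}\|\cT_0\|_{L^2}^2\lesssim\frac{\lambda}{g\alpha}S^2 .
\]
This is $\lesssim S_*^2$ provided that $g^3\alpha\gtrsim\lambda$. Since $\alpha\lesssim\mu$ and $b\ge3\sigma-1>0$, we have indeed
\[
g^3\alpha=\lambda^{3-6\sigma}\mu^{3b}\alpha^{1-3\sigma}\gtrsim\lambda^{3-6\sigma}\mu^{6\sigma-2}\ge\lambda .
\]
This completes the proof of Proposition~\ref{pnonlin}.

\section{The conservation of mass in frequency windows}\label{senergy}

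We now turn to the interactions of nearby frequencies. For a real symbol $m(\xi_1,\dots,\xi_4)$, let $Q_m(v)$ be the function obtained by inserting $m$ in the quadrilinear expression $F(v,v,v)\cdot\bar v$ and taking the imaginary part. Let $\Delta=\xi_1-\xi_2+\xi_3-\xi_4$. The form $F(z_1,z_2,z_3)\cdot\bar z_4$ is symmetric in $z_1,z_3$ and in $z_2,z_4$, and is conjugated when the two pairs are exchanged. So $Q_m$ is unchanged if $m$ is symmetrized within each pair and antisymmetrized between the pairs. This is how the Hamiltonian structure is used.

For a real function $a$ set
\[
\begin{split}
\chi_r&=\chi\Big(\frac{\xi_1-\xi_2}r\Big)\chi\Big(\frac{\xi_3-\xi_2}r\Big)\chi\Big(\frac\Delta r\Big),\\
m_{r,a}&=\tfrac12\big[a(\xi_2)+a(\xi_1-\xi_2+\xi_3)-a(\xi_1)-a(\xi_3)\big]\chi_r .
\end{split}
\]
For a weight $A$ we define the \emph{flux}
\[
D_r(a,A;J)=\int_J\!\int A\,Q_{m_{r,a}}(v)\,dxdt .
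\]
It is linear in $a$, vanishes for affine $a$, and only involves frequencies within $6r$ of the support of $a''$. The core of the argument is the following statement, which is local in frequency.

\begin{proposition}\label{plocal}
For each $K\geq0$ there are $N\ge6B$, $0<\kappa\le\frac14$ and $\eta_0>0$ with the following property. Let $\eta\le\eta_0$ and $|J|\le\eta^{-K}$. Suppose that $v\in C^1(J;H^\infty)$ satisfies
\begin{equation}\label{hyp}
\sup_{t\in J}\int_{-N}^N|\hat v|^2d\xi\le\eta,\qquad\sup_{I=I(c,1),\ |c|\le N}\|P_{10I}(Lv-F_1(v))\|_{Y_I(J)}\le\eta .
\end{equation}
Then
\begin{equation}\label{conc1}
\|P_{I_0}v\|_{Z_1(J)}^2\lesssim\eta,\qquad\osc_J\|P_{I_0}v\|_{L^2}^2\lesssim\eta^{1+\kappa}.
\end{equation}
Also, for all weights $A$ and all smooth $a$ with $a''$ supported in $[-2,2]$,
\begin{equation}\label{conc2}
|D_1(a,A;J)|\lesssim_a\eta^{1+\kappa}.
\end{equation}
\end{proposition}

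\begin{proof}
Fix $K_*$. We choose $\kappa=\kappa(K_*)$ below, and prove the statement for all $K\le K_*$ by induction in steps of size $\kappa$. For $K=0$ and $N=6B$, Bernstein's inequality gives $\|P_{I_0}F_1(v)\|_{L^1L^2}\lesssim\eta^{\frac32}$ and $|D_1|\lesssim\eta^2$, and we conclude by Lemma~\ref{llin}.

Assume the statement for $K$, with the constant $N$. Let $|J|\le\eta^{-K-\kappa}$, and let \eqref{hyp} hold with $16B+3N$ in place of $N$. Set
\[
\Lambda=\eta^{-2\kappa},\qquad\rho\approx\eta^{(2K_*+10)\kappa},
\]
with $\rho$ a power of $4$. Below we lose factors $\rho^{-C(K_*+1)}$ with $C$ universal. We take $\kappa$ so small that these are at most $\eta^{-\frac18}$, and then take $\eta$ small.

{\bf Step 1. Bounds with a loss.} Let $R_r=6B+(10B+2N)r$. For $\rho/B\le r\le1$ and $I=I(c,r)$ we claim that
\begin{align}
\|P_{10I}(F_1-F_r)(v)\|_{Y_I(J)}&\le\eta^{\frac54},&&|c|\le R_r+Nr,\label{D1}\\
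\|P_Iv\|_{Z_I(J)}^2&\lesssim\eta^{1-\kappa}r^{-K},&&|c|\le R_r.\label{D2}
\end{align}
The first bound is trivial for $r=1$. Suppose that it holds at the scale $r$, and transform $I$ to $I_0$. By \eqref{mono} the new function satisfies \eqref{hyp} with $\eta'=C\eta/r$. Its time interval is a union of $O(\eta^{-\kappa}r^{-K})$ intervals of length at most $\eta'^{-K}$. On each of them we apply \eqref{conc1}, and \eqref{D2} follows. Next, \eqref{D2} at all scales $\ge r$ and Corollary~\ref{ctrans} imply \eqref{D1} at the scale $r/2$. The constants are absorbed by a power of $\eta$, so they do not accumulate.

By \eqref{D2} with $r=\frac12$ and \eqref{mono}, each fixed smooth multiplier $q$ supported in $[-10,10]$ satisfies
\begin{equation}\label{lossy}
\|q(D)v\|_{Z_1(J)}^2\lesssim\eta^{1-\kappa}.
\end{equation}

{\bf Step 2. Negligible terms.} Let $m$ be supported where $|\xi_4|,|\Delta|\le20$ and all $|\xi_j|\le5B$, with $|\partial^km|\lesssim\rho^{-|k|}$. Suppose that $m$ vanishes on the set where $\Delta=0$ and $|\xi_1-\xi_2|,|\xi_3-\xi_2|\le\rho$. We claim that, on any subinterval of $J$,
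\begin{equation}\label{negl}
\Big|\iint A\,Q_m(v)\,dxdt\Big|\lesssim\eta^{\frac54}.
\end{equation}

Split each frequency into windows of radius $\rho/B$. If Proposition~\ref{bilinear} applies to both pairs $(1,2)$, $(3,4)$, or to both pairs $(3,2)$, $(1,4)$, then we conclude by \eqref{D2}. Otherwise we use
\[
\Delta=(\xi_1-\xi_2)+(\xi_3-\xi_4)=(\xi_3-\xi_2)+(\xi_1-\xi_4)
\]
to see that these four differences are at most $|\Delta|+\rho/2$. Then all $|\xi_j|\le100$, and our piece of $m$ vanishes where $\Delta=0$. Dividing it by $\Delta$, we write the corresponding part of $Q_m$ as an $x$ derivative, which we move onto $A$. The curve $\gamma$ is admissible for all four windows. We put two factors in $L^\infty$, and the other two in $L^2$ along the translates of $\gamma$. Again \eqref{D2} gives \eqref{negl}.

There are two consequences. First, if $a''$ is supported in $[-8,8]$ and $|\partial^ka'|\lesssim\rho^{-k}$, then
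\begin{equation}\label{range}
D_r(a,A)=D_\rho(a,A)+O(\eta^{\frac54}),\qquad\rho\le r\le1 .
\end{equation}
Second, let $p,q$ be real multipliers supported in $[-10,10]$ with $|\partial^kp|+|\partial^kq|\lesssim\rho^{-k}$. Then for $w_1=p(D)v$ and $w_2=q(D)v$,
\begin{equation}\label{ident}
\text{both sides of \eqref{mass}}=D_\rho(pq,A;[t_1,t_2])+O(\eta^{\frac54}).
\end{equation}
Indeed, the contribution of $Lv-F_1(v)$ is $O(\eta^{\frac54})$ by \eqref{hyp} and \eqref{lossy}. That of $F_1(v)$ has a symbol $m$ for which $(1-\chi_\rho)m$ is negligible. On $\Delta=0$ we have $\chi_\rho m=2\chi_\rho\,(pq)(\xi_4)$, and after symmetrization this agrees there with $m_{\rho,pq}$. So the difference is negligible too.

{\bf Step 3. The flux where the density is low.} Let $\varphi\ge0$ be a smooth even function supported in $[-1,1]$, with integral $1$. Let $\varphi_r=r^{-1}\varphi(\cdot/r)$, and let $k_{\xi,r}(\zeta)$ be the convolution of $(\zeta-\xi)_+$ with $\varphi_r$. Let $r\in\{\rho,\rho^{\frac12}\}$. By \eqref{divide} we can cut $J$ into $O(r^{-1})$ intervals, which we call $r$-intervals, on which
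\[
\|P_{10I_0}(Lv-F_1(v))\|_{Y_1}\le\eta r^{\frac12}.
\]
If $J'$ is contained in an $r$-interval and $|\xi|\le4$, we claim that
\begin{equation}\label{light}
\sup_{J'}\int_{\xi-Nr}^{\xi+Nr}|\hat v|^2d\zeta\lesssim\Lambda\eta r\quad\Longrightarrow\quad|D_\rho(k_{\xi,r},A;J')|\ll\Lambda\eta r^2 .
\end{equation}
To see this, transform $I(\xi,r)$ to $I_0$. This maps $A$ to another weight. By \eqref{mono} and \eqref{D1}, the new function satisfies \eqref{hyp} with $\eta'=C\Lambda\eta$. Its time interval has length at most $\rho\eta^{-K-\kappa}\le\eta'^{-K}$. Then \eqref{conc2} gives $|D_r(k_{\xi,r},A;J')|\lesssim r^2\eta'^{1+\kappa}$, and \eqref{light} follows from \eqref{range}.

{\bf Step 4. Frequencies where the density stays low.} We show that within $O(\Lambda^{-1})$ of each point of $[-\frac52,\frac52]$ there is a $\xi_0$ with
\begin{equation}\label{barrier}
\sup_{J}\int_{\xi_0-Nr}^{\xi_0+Nr}|\hat v|^2d\zeta\lesssim\Lambda\eta r,\qquad r=\rho^{\frac12}.
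\end{equation}
We find it by touching a convex function with parabolas, as in the proof of the Alexandrov-Bakelman-Pucci estimate. Let $t_0=\min J$ and $q=\chi(\cdot/4)$. For $|\xi|\le\frac72$ set
\[
\Phi(t,\xi)=\int q\,k_{\xi,\rho}|\hat v(t)|^2d\zeta+D_\rho\big((1-q)k_{\xi,\rho},1;[t_0,t]\big).
\]
By \eqref{ident} with $A=1$,
\begin{equation}\label{Phi}
\Phi(t_2,\xi)-\Phi(t_1,\xi)=D_\rho(k_{\xi,\rho},1;[t_1,t_2])+O(\eta^{\frac54}).
\end{equation}
We have $(1-q)k_{\xi,\rho}=(\zeta-\xi)a_0(\zeta)$ with $a_0=(1-q)1_{\zeta>0}$. So the second term in $\Phi$ is affine in $\xi$. Its slope is $O(\eta)$, by \eqref{range} and by \eqref{conc2}, centered at frequency $6$ and applied on $O(\eta^{-\kappa})$ subintervals. Thus
\[
|\partial_\xi\Phi|\lesssim\eta,\qquad\partial_\xi^2\Phi=\varphi_\rho*|\hat v|^2\ge0 .
\]

Let $\Psi$ be a parabola with vertex in $[-3,3]$ and $\Lambda\eta\le\Psi''\le2\Lambda\eta$. Set
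\[
E(t)=\max_\xi\big(\Phi(t,\xi)-\Psi(\xi)\big),\qquad d(t,\xi)=E(t)-\Phi(t,\xi)+\Psi(\xi)\ge0 .
\]
The zeros of $d$ are within $O(\Lambda^{-1})$ of the vertex. For $|\xi|\le\frac{13}4$ and $\rho\le h\ll1$, the second difference of $\Phi$ at $\xi$ with step $4h$ is at most $16h^2\Psi''+2d$. Hence
\begin{equation}\label{touch}
\int_{\xi-h}^{\xi+h}|\hat v(t)|^2d\zeta\lesssim\Lambda\eta h+h^{-1}d(t,\xi).
\end{equation}

We claim that on each $\rho$-interval the oscillation of $E$ is at most $e_0=\Lambda\eta\rho^2$. Suppose that this holds on a subinterval $J'$. Take $t_1\in J'$ and a zero $\xi$ of $d(t_1,\cdot)$. Consider the largest interval around $t_1$ in $J'$ on which $d(t,\xi)\le2e_0$. There \eqref{touch}, \eqref{light} and \eqref{Phi} give
\[
|\Phi(t,\xi)-\Phi(t_1,\xi)|\le e_0/2,
\]
and hence $d(t,\xi)\le\frac32e_0$. So this interval is all of $J'$. It follows that $E(t)\ge E(t_1)-e_0/2$ for all $t,t_1\in J'$, that is, $\osc_{J'}E\le e_0/2$. The claim follows by continuity. Summing over the $\rho$-intervals,
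\begin{equation}\label{oscE}
\osc_JE\lesssim\Lambda\eta\rho .
\end{equation}

Now take $\Psi_1$ with vertex at the given point and $\Psi_1''=\Lambda\eta$. Let $\xi_0$ maximize $\Phi(t_0,\cdot)-\Psi_1$, and set $\Psi_2=\Psi_1+\frac12\Lambda\eta(\xi-\xi_0)^2$. The corresponding functions $E_1$ and $E_2$ agree at $t_0$. If $\xi(t)$ maximizes $\Phi(t,\cdot)-\Psi_2$, then by \eqref{oscE}
\[
\tfrac12\Lambda\eta(\xi(t)-\xi_0)^2\le E_1(t)-E_2(t)\lesssim\Lambda\eta\rho .
\]
So $|\xi(t)-\xi_0|\lesssim\rho^{\frac12}$, and \eqref{touch} at $\xi(t)$, with $h\approx\rho^{\frac12}$, gives \eqref{barrier}.

{\bf Step 5. Conclusion.} Let $r=\rho^{\frac12}$. Choose points $\zeta_1<\dots<\zeta_l$ in $[-3,3]$ which satisfy \eqref{barrier}, with $\zeta_1<-2$, $\zeta_l>2$ and gaps $O(\Lambda^{-1})$. Summing \eqref{light} over the $r$-intervals gives
\[
|D_\rho(k_{\zeta_j,r},A;J)|\lesssim\Lambda\eta r\le\eta^{1+\kappa}.
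\]
Given $a$, let $\tilde a$ be its piecewise linear interpolant at these points, with $\tilde a=a$ outside $[\zeta_1,\zeta_l]$. Up to an affine function, $\varphi_r*\tilde a$ is a combination of the $k_{\zeta_j,r}$, with coefficients bounded in $l^1$. So its flux is $O(\eta^{1+\kappa})$.

The remainder $p=a-\varphi_r*\tilde a$ is supported in $[-4,4]$ and is $O(\Lambda^{-1})$ in $C^1$. Hence its kernel is $O(\Lambda^{-1})$ in $L^1$. We use \eqref{ident} with this $p$ and $q=\chi(\cdot/4)$, and bound the left side of \eqref{mass} by \eqref{lossy}. This yields
\[
|D_\rho(p,A;J)|\lesssim\Lambda^{-1}\eta^{1-\kappa}+\eta^{\frac54}\lesssim\eta^{1+\kappa}.
\]
Thus $|D_\rho(a,A;J)|\lesssim_a\eta^{1+\kappa}$, and the same holds on each subinterval of $J$. Now \eqref{conc2} follows from \eqref{range}. For \eqref{conc1} we use \eqref{ident} with $p=q=\chi$, once in Lemma~\ref{llin} and once with $A=1$.
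\end{proof}

We can now prove Proposition~\ref{penergy}. Take $N$ and $\kappa$ from Proposition~\ref{plocal} for the exponent $K'=K+2(1-2\sigma/\theta)^{-1}$, and fix $C_1=100(N+B)$. Let $I=I(c,r)\in\mathcal I$. Choose $\lambda\approx|c|+r$ with $\lambda\ge|c|+(N+20)r$, so that $\lambda^\theta\lesssim r$. Set $v=u-h_\lambda$, with $h_\lambda$ as in \eqref{hnu}. For a window $I'$ of radius $r$, centered within $Nr$ of $c$, we have
\[
P_{10I'}(Lv-F_r(v))=P_{10I'}\Big(f_\lambda+\sum_{r<r'\le C_2\lambda}G_{r'}(u)+F_r(u)-F_r(v)\Big).
\]
We estimate the three parts in $Y_{I'}$.
\begin{itemize}
\item The first is $O(\e^3\lambda^b)$ by \eqref{hnu} and \eqref{mono}.
\item The second is $O(\e^3\lambda^{3\sigma}r^{-1})$ by Corollary~\ref{ctrans}. By the choice of $C_1$, all the windows needed there are in $\mathcal I$.
\item In the third, we put $h_\lambda$ in $Y_\lambda$ and the other two factors, which have frequency $\lesssim\lambda$, in $L^\infty$. This gives $O(\e^5\lambda^{2\sigma-1+b})$.
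\end{itemize}
Since $b\le2\sigma-\frac12$ and $\lambda^{2\sigma}\lesssim r\le\lambda$, we obtain
\[
\|P_{10I'}(Lv-F_r(v))\|_{Y_{I'}}\lesssim\e^3\lambda^{2\sigma}r^{-\frac12}.
\]

Suppose that $\|u\|_{L^\infty\cB}\lesssim\e_1$, where $\e^{\frac54}\le\e_1\lesssim\e$. After transforming $I$ to $I_0$, the function $v$ then satisfies \eqref{hyp} with
\[
\eta=C\e_1^2\lambda^{2\sigma}r^{-1}\le\e\,r^{2\sigma/\theta-1},
\]
on a time interval of length $r^2T\le\eta^{-K'}$. We apply Proposition~\ref{plocal} twice. First take $\e_1=\e$ and $c=0$. The second part of \eqref{conc1}, together with \eqref{hnu}, gives
\[
\|u\|_{L^\infty\cB}\lesssim\|u_0\|_\cB+\e^{1+\kappa}.
\]
Then take $\e_1$ to be the right side. The first part of \eqref{conc1}, together with \eqref{MZ}, gives $\|P_Iu\|_{Z_I}\lesssim\e_1\lambda^\sigma$ for all $I\in\mathcal I$. This is Proposition~\ref{penergy}.

\section{Norm inflation}\label{sinflation}

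Here we prove Theorem~\ref{inflation}, so $F$ is the nonlinearity in \eqref{cnls}. It commutes with diagonal unitary matrices. We write $F'$ for its real linear differential. Until the last step all functions are even in $x$. We need a stable soliton with two different time frequencies.

\begin{lemma}\label{lsol}
Let $\beta>0$, $\beta\ne1$. There are a matrix $\omega=\mathrm{diag}(\omega_1,\omega_2)$ with $\omega_1\ne\omega_2$, and a real Schwartz solution $Q=(Q_1,Q_2)$ of $Q''-\omega Q=F(Q)$ with $\int Q_1Q_2\,dx\neq0$, for which the following holds. Let
\[
\cH=-\partial_x^2+\omega+F'(Q),\qquad\cL=-i\cH,\qquad\cK=\mathrm{span}_\R\{(iQ_1,0),(0,iQ_2)\}.
\]
Then $\cL\cK=0$, and $e^{t\cL}$ is uniformly bounded on $L^2_{\mathrm{even}}/\cK$.
\end{lemma}

\begin{proof}
We follow the approach of Weinstein \cite{W}. Let $L_a=-\partial_x^2+1-a\sech^2x$. We recall from there that $L_2\ge0$, that $L_6$ has no even kernel, and that both are coercive in $H^1$ on the even functions orthogonal to $\sech x$.

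For $\omega_1=\omega_2=1$ we have the solution $Q_1=Q_2=(1+\beta)^{-\frac12}\sech x$. Then $\cH$ acts as $L_2$ on imaginary parts. On real parts it acts as $L_6$ on the sum of the components, and as $L_a$ on their difference, with $a=\frac{6-2\beta}{1+\beta}<6$. Since $L_a\ge L_6$, $\cH$ is coercive on the even $r$ with $\int r_jQ_j\,dx=0$, $j=1,2$. Moreover $L_a$ has no even kernel. For $\beta>1$ it is positive. For $\beta<1$ it has a negative eigenvalue with an even eigenfunction, and is positive on a subspace of codimension one. So the implicit function theorem gives solutions $Q$ for all nearby $\omega$, and the coercivity persists. We fix one with $\omega_1\ne\omega_2$.

We have $\cH\partial_{\omega_j}Q=-Q_je_j$, so $\cL\partial_{\omega_j}Q\in\cK$. The matrix $\int Q_i\partial_{\omega_j}Q_i\,dx$ is invertible, since a null vector would contradict the coercivity. Thus $\cK$ and the $\partial_{\omega_j}Q$ span an invariant symplectic subspace, on which $e^{t\cL}$ is the identity modulo $\cK$. On its symplectic complement the conserved form $\re\langle\cH r,r\rangle$ is coercive. There $e^{t\cL}$ is bounded in $H^1$, by symplectic duality in $H^{-1}$, and by interpolation in $L^2$.
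\end{proof}

{\bf The initial data.} Let $p=\frac{1+\sqrt{17}}2\in(2,3)$, and note that
\begin{equation}\label{p}
-s_*=\frac1p=\frac{p+1}{2p+4}.
\end{equation}
Let $c>0$ be a small constant and let $R\to\infty$. Implicit constants do not depend on $c$ until it is fixed. Set
\[
T=R^p,\qquad\e=c/T,\qquad\ell=RT/c,\qquad k=(R^2+\omega_2-\omega_1)^{\frac12}.
\]
Let $\phi$ be an even Schwartz function with $\phi(0)=1$ and with $\hat\phi\ge0$ supported in $[-1,1]$. Let $w$ solve $Lw=0$ with
\[
w(0)=\big(\e\cos(kx)\phi(x/\ell),\,0\big).
\]
Then $|w|\le\e$ and $\|w\|_{L^2}^2\lesssim R/T$. Let $u$ be the solution to \eqref{cnls} with data $Q+w(0)$. By the conservation laws, $\|u\|_{L^2_x}\lesssim1$ and $\|u\|_{L^\infty}\lesssim R$.

Define continuous phases $\vartheta_j(t)=\arg\int u_jQ_j\,dx$ with $\vartheta_j(0)=0$, and set $\Gamma=\mathrm{diag}(e^{i\vartheta_1},e^{i\vartheta_2})$. We solve the linearized equation approximately by
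\[
z^0=w,\qquad Lz^{j+1}=F'(\Gamma Q)z^j,\quad z^{j+1}(0)=0,\qquad z=z^0+\dots+z^3 .
\]
We write $u=\Gamma(Q+r)+z$, so that $r(0)=0$. We claim that on $[0,T]$
\begin{equation}\label{boot}
\|r\|_{L^\infty L^2}\le\e,\qquad\|z\|_{L^\infty}\le2\e .
\end{equation}
By continuity it suffices to assume this on a subinterval $[0,T']$, and to improve it there.

{\bf The phases.} By \eqref{boot} we have $\int u_jQ_j\,dx=e^{i\vartheta_j}\|Q_j\|_{L^2}^2+O(\e)$. Using also $\e R\ll1$ for the cubic terms,
\[
\frac d{dt}\int u_jQ_j\,dx=i\int\big(u_jQ_j''-F_j(u)Q_j\big)dx=i\omega_je^{i\vartheta_j}\|Q_j\|_{L^2}^2+O(\e).
\]
Hence the phases are well defined, and
\begin{equation}\label{phase}
|\vartheta_j'-\omega_j|\lesssim\e,\qquad|\vartheta_j-\omega_jt|\lesssim c .
\end{equation}

{\bf The scattered waves.} Let $\mathcal A$ be the algebra of restrictions to $[0,T']$ of Fourier transforms of finite measures. We have $\|f\|_{\mathcal A}\lesssim\|f\|_{L^\infty}+T\|f'\|_{L^\infty}$ and $\|e^{i\tau t}\|_{\mathcal A}=1$. So \eqref{phase} gives $\|e^{i\vartheta_j}\|_{\mathcal A}\lesssim1$. Set
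\[
\|z\|_{(N)}=\int\langle|\xi|-R\rangle^N\|\hat z(\cdot,\xi)\|_{\mathcal A}\,d\xi .
\]
This dominates the $L^\infty$ norm, and $\|w\|_{(N)}\lesssim_N\e$. The solution of $i\partial_ty-\xi^2y=e^{i\tau t}$, $y(0)=0$, has $\mathcal A$ norm $\lesssim\min\{T,|\tau+\xi^2|^{-1}\}$. For a Schwartz function $q$ we have, uniformly in $\tau$,
\[
\int\langle|\xi|-R\rangle^N|q(\xi-\xi')|\min\{T,|\tau+\xi^2|^{-1}\}\,d\xi\lesssim\frac{\log R}R\langle|\xi'|-R\rangle^{N+4}.
\]
Indeed, the integral of the minimum over a unit interval in $|\xi|\ge R/2$ is $O(R^{-1}\log R)$, while for $|\xi|\le R/2$ we have $T\lesssim R^{-1}\langle|\xi|-R\rangle^4$. The coefficients of $F'(\Gamma Q)$ are Schwartz functions times products of the $e^{\pm i\vartheta_j}$. Therefore
\begin{equation}\label{born}
\|z^j\|_{(N)}\lesssim_N\e\,(R^{-1}\log R)^j .
\end{equation}
This improves the second bound in \eqref{boot}. Since $p<3$, it also gives $\|F'(\Gamma Q)z^3\|_{L^2_x}\le\e^2$ for large $R$.

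{\bf The remainder.} Let
\[
\mathcal N=F(u)-F(\Gamma Q)-F'(\Gamma Q)(u-\Gamma Q).
\]
The equation for $r$ is
\[
r_t=\cL r-i(\vartheta'-\omega)(Q+r)-i\Gamma^{-1}\big(\mathcal N+F'(\Gamma Q)z^3\big),
\]
where $\vartheta'=\mathrm{diag}(\vartheta_1',\vartheta_2')$. Comparing $F(u)$ with $F(\Gamma Q+z)$, we see that $|L(\Gamma r)|\lesssim(1+|u|^2)|r|$, up to terms which are $O(\e)$ in $L^\infty L^2$. By the Strichartz estimates, $\|r\|_{L^4L^\infty}\lesssim\e$ on unit time intervals. Also
\[
\|\mathcal N\|_{L^2_x}\lesssim\|u-\Gamma Q\|_{L^\infty_x}^2 ,
\]
so $\mathcal N$ is $O(\e^2)$ in $L^1L^2$ on each such interval. Since $i(\vartheta'-\omega)Q\in\cK$, Lemma~\ref{lsol} and Duhamel's formula give
\[
\mathrm{dist}_{L^2}(r(t),\cK)\lesssim T\e^2=c\e .
\]
By the definition of $\vartheta_j$ and \eqref{born},
\[
\Big|\im\int r_jQ_j\,dx\Big|\le\Big|\int z_jQ_j\,dx\Big|\lesssim\e/R .
\]
Hence $\|r\|_{L^2_x}\lesssim(c+R^{-1})\e$, and \eqref{boot} is proved.

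{\bf The output at frequency $-R$.} The second component of $F'(\Gamma Q)w$ is
\[
-2\beta Q_1Q_2\big(e^{i(\vartheta_2-\vartheta_1)}w_1+e^{i(\vartheta_1+\vartheta_2)}\bar w_1\big),
\]
and on $[0,T]$ we have $w_1=\e e^{-ik^2t}\cos kx+O(c\e\langle x\rangle)$. Let $|\xi+R|\le\ell^{-1}$, so that $|\xi^2-R^2|T\lesssim c$. We compute $\hat z_2^1(T,\xi)$ from Duhamel's formula, using \eqref{phase}. By the choice of $k$ the first term is resonant, while the second one oscillates with frequency $\approx2R^2$. Since $\e T=c$, we get
\[
|\hat z^1_2(T,\xi)|=c\,\beta\,|\widehat{Q_1Q_2}(0)|+O(c^2)+o(1).
\]
We now fix $c$, so that this is bounded from below. On the same frequency interval $\hat Q=o(1)$. By \eqref{born} and Duhamel's formula, $\hat z^2$ and $\hat z^3$ are $O(\e TR^{-1}\log R)=o(1)$. Finally $w_2=0$, and $\|r\|_{L^2_x}^2\le\e^2=o(\ell^{-1})$. Thus
\begin{equation}\label{signal}
\int_{|\xi+R|\le\ell^{-1}}|\hat u(T,\xi)|^2d\xi\gtrsim\ell^{-1}.
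\end{equation}

{\bf Rescaling.} Let $\lambda=\log R$ and $m=\lambda\ell\approx\lambda R^{p+1}$. Apply to $u$ the Galilean transformation which moves the frequency $-R$ to $0$, and then scale by $m$. We obtain a solution $U$ with Schwartz data and
\[
\|U(m^{-2}t)\|_{H^s}^2=m\int\langle m(\xi+R)\rangle^{2s}|\hat u(t,\xi)|^2d\xi .
\]
By \eqref{signal}, at the time $m^{-2}T\to0$ this is $\gtrsim\lambda^{1+2s}\to\infty$.

At time zero, $\hat Q$ decays rapidly, while $\hat w$ is supported at distance $\gtrsim R^{-1}$ from $-R$, because $\omega_1\neq\omega_2$. Hence
\[
\begin{split}
\|U(0)\|_{H^s}^2&\lesssim m(mR)^{2s}+\frac{mR}T\Big(\frac mR\Big)^{2s}\\
&\lesssim\lambda^{1+2s}\big(R^{p+1+2s(p+2)}+R^{2+2sp}\big).
\end{split}
\]
By \eqref{p}, both exponents are negative for $s<s_*$. This proves Theorem~\ref{inflation}.

\end{document}
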